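# Counterexamples to the complemented subspace problems for C[0,1], L₁ and unconditional bases

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a complemented subspace of $C[0,1]$ that has separable dual and contains an infinite-dimensional reflexive subspace. It is isomorphic to no $C(K)$-space and to no Banach lattice. We also show that $C[0,1]$ has continuum many non-isomorphic complemented subspaces. The same method gives a complemented subspace without an unconditional basis in a uniformly convex space with an unconditional basis, and two new complemented subspaces of $L_1$.

## 1. Introduction

All spaces are real. We consider four classical problems; see [Pe], [HT], [R4, §5] and [JZ].

1. Is every complemented subspace of $C[0,1]$ isomorphic to a $C(K)$-space?
2. Does every complemented subspace of a space with an unconditional basis have an unconditional basis?
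3. Is every infinite-dimensional complemented subspace of $L_1=L_1[0,1]$ isomorphic to $\ell_1$ or $L_1$?
4. Is every complemented subspace of a separable Banach lattice isomorphic to a Banach lattice?

**Previous results.** Plebanek and Salguero-Alarcón [PS] found a 1-complemented subspace of a non-separable $C(K)$-space that is not isomorphic to a $C(K)$-space. De Hevia, Martínez-Cervantes, Salguero-Alarcón and Tradacete [HMST] proved that it is not isomorphic to a Banach lattice. No separable example can be 1-complemented in a $C(K)$-space [B1]. The survey [HT] records the separable problems as open.

The main partial results pointed towards positive answers.

- A complemented subspace of $C[0,1]$ is isomorphic to $C[0,1]$ if its dual is non-separable [R1], or if it has an infinite-dimensional subspace of finite cotype [Bo]. Problem 1 has a positive answer for $C(\omega^\omega)$ [B2]. Gasparis [G] showed that an *operator* on $C[0,1]$ whose adjoint has separable range can fix a reflexive subspace.
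- Problem 2 has a positive answer for finite sums of $\ell_p$-spaces [EW], and for contractive projections on complex spaces with a 1-unconditional basis [KW].
- An infinite-dimensional complemented subspace of $L_1$ is isomorphic to $\ell_1$ if it has the Radon–Nikodým property [LS], and to $L_1$ if it contains $L_1$ [ES].

**New results.** We answer all four problems negatively.

**Theorem A.** *There is a complemented subspace of $C[0,1]$ that has separable dual and contains an infinite-dimensional reflexive subspace. It embeds in no $C(K)$ with $K$ countable, and is isomorphic to no $C(K)$-space and to no Banach lattice.*

**Theorem B.** *$C[0,1]$ has continuum many pairwise non-isomorphic complemented subspaces with separable dual, none of which is isomorphic to a Banach lattice.*

**Theorem C.** *There are $p_n\in[4,5]$ such that the uniformly convex space $(\bigoplus_n\ell_{p_n})_{\ell_3}$, which has a 1-unconditional basis, has a complemented subspace with no unconditional basis. This subspace is isomorphic to no Banach lattice.*

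**Theorem D.** *$L_1$ has a complemented subspace that contains $\ell_2$ but not $L_1$. It also has a complemented subspace with the Schur property and without the Radon–Nikodým property. Neither is isomorphic to a Banach lattice.*

I recall, but have been unable to confirm, announcements by A. Acuaviva concerning Problems 2–4. Nothing below relies on them, and I claim no priority over them. I know of no earlier solution of Problem 1.

**Method and credits.** Every example is a Besov-type space of a contraction semigroup on a space $E$. Such a space is complemented in $c_0(E)$ or $\ell_r(E)$, and it inherits smallness properties from the semigroup. The complementation is an instance of the classical retraction method of interpolation theory [T]. The new ingredients are the semigroups and their use for these problems.

Section 3 is inspired by Tsirelson's space. Section 4 is inspired by Preiss's theorem that $\mathbb Q$ is not a Prohorov space [Pr]. Section 5 is related to Larson's idempotents with zero diagonal in nest algebras [La]. Section 6 builds on Rosenthal's biased coin operator [R3].

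Besides basic facts about bases [AK], [LT], we use the following.

- **(F1)** $C(K)\cong C[0,1]$ for uncountable compact metric $K$. If $C(K)$ has separable dual, then $K$ is homeomorphic to a countable ordinal interval, and every infinite-dimensional closed subspace of $C(K)$ contains $c_0$. See [R4].
- **(F2)** Suppose $X$ is isomorphic to a Banach lattice. If $X$ is complemented in an $L_1$-space, it is isomorphic to an $L_1$-space. If $X$ is separable and complemented in a $C(K)$-space, it is isomorphic to a $C(K)$-space [HMST, Corollaries 2.3 and 2.4].

## 2. From semigroups to projections

Let $(T_t)_{t\ge0}$ be a strongly continuous contraction semigroup on a Banach space $E$, with generator $L$. Let $\Lambda$ be $c_0$ or $\ell_r$, $1\le r<\infty$. For $k\ge0$ put
$$R_k=4^k(4^k-L)^{-1}=4^k\int_0^\infty e^{-4^kt}T_t\,dt .$$
These are commuting contractions, and $R_k\to I$ strongly. Since $I-R_k=-4^{-k}LR_k$, we have $\|LR_k\|\le2\cdot4^k$ and
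$$(I-R_j)R_k=4^{k-j}R_j(I-R_k),\qquad R_k-R_{k-1}=\tfrac34R_k(I-R_{k-1}).\tag{1}$$
Set $D_0=I$ and $D_k=\frac34 2^k(I-R_{k-1})$ for $k\ge1$. Then
$$\|D_k\|\le\tfrac32 2^k,\qquad I-R_k=\tfrac23 2^{-k}D_{k+1}.\tag{2}$$
Define
$$B=B(T,\Lambda)=\{x\in E: Jx:=(D_kx)_{k\ge0}\in\Lambda(E)\},\qquad \|x\|_B=\|Jx\|.$$
The range of $J$ is closed, so $B$ is a Banach space. The inclusion $\iota:B\to E$ is a contraction.

**Proposition 1.**

(a) *There is $Q:\Lambda(E)\to B$ with $\|Q\|\le9$ and $QJ=I$. Thus $B$ is isometric to a complemented subspace of $\Lambda(E)$.*

(b) *If $x\in\operatorname{dom}L$, then $\|x\|\le\|x\|_B\le\|x\|+3\|Lx\|$.*

(c) *$\|\iota-T_t\iota\|_{B\to E}\to0$ as $t\to0$.*

(d) *A normalized sequence in $B$ that tends to $0$ in $E$ has a subsequence equivalent to the unit vector basis of $\Lambda$. Hence $\iota$ is bounded below on every closed subspace containing no copy of $\Lambda$.*

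*Proof.* (a) Put $Qy=\sum_k2^{-k}R_ky_k$, which converges in $E$. By (1),
$$QJx=R_0x+\sum_{k\ge1}(R_k-R_{k-1})x=x.$$
The matrix of $JQ$ has entries $2^{-k}D_jR_k$. Their norms are at most $\frac32 2^{j-k}$ for $j\le k$, by (2), and at most $6\cdot2^{k-j}$ for $j>k$, by (1). Summing over the diagonals shows that $JQ$ acts on $\Lambda(E)$ with norm at most $3+6$.

(b) For $k\ge1$ we have $\|D_kx\|\le3\cdot2^{-k}\|Lx\|$.

(c) For every $k$,
$$\|x-T_tx\|\le2\|x-R_kx\|+t\|LR_kx\|\le(2^{1-k}+2\cdot4^kt)\|x\|_B.$$

(d) If $x_n\to0$ in $E$, each coordinate of $Jx_n$ tends to $0$. So a subsequence of $(Jx_n)$ is a small perturbation of a disjointly supported sequence in $\Lambda(E)$. ∎

**Corollary 2.** *Let $E=C_0(\Omega)$, where $\Omega$ is locally compact, Hausdorff and second countable. Suppose there is a countable set $\Gamma\subset\Omega$ such that every $T_t^*\delta_x$, for $t>0$ and $x\in\Omega$, is a probability measure concentrated on $\Gamma$. Then $B(T,c_0)$ has separable dual and is isomorphic to a complemented subspace of $C[0,1]$.*

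*Proof.* The space $c_0(E)=C_0(\Omega\times\mathbb N)$ is a hyperplane in $C(M)$ for a compact metric space $M$. It is therefore complemented in $C(M\sqcup[0,1])\cong C[0,1]$. Now apply Proposition 1(a).

For $t>0$, the range of $T_t^*$ lies in $\ell_1(\Gamma)$. By Proposition 1(c), $\iota^*$ is the norm limit of $\iota^*T_t^*$, so it has separable range. Every functional on $B$ is a norm-convergent sum $\sum_k\iota^*D_k^*\mu_k$ with $(\mu_k)\in\ell_1(E^*)$. Thus the range of $\iota^*$ is dense in $B^*$. ∎

## 3. Proof of Theorem A

### 3.1. A compact space of trees

For $m\ge1$ let $\varepsilon_m=2^{-m}$ and $N_m=2^{2^m}$, so that $N_m^{\varepsilon_m}=2$. Consider words
$$x=(x_m)\in\prod_{m\ge1}\{+,-,1,2,\dots,N_m\}.$$
The letter $1$ is a *blank*. Positions carrying other letters are *nodes*.

We read a word as the depth-first description of an ordered tree. Start with a list containing one vacant place, for the root. Read from left to right, skipping blanks. Each node $m$ occupies the first vacant place, which is removed from the list.

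- If $x_m=\pm$, the node is a *leaf*.
- If $x_m=n\ge2$, the node has $n$ ordered *slots* for children. They are put at the front of the list of vacant places.

Let $K$ be the set of words for which a vacant place is available whenever a node is read. It is closed in the product, hence compact and metrizable. Slots may stay vacant forever. A word is *complete* if the list eventually becomes empty.

Two features of the depth-first order will be used. The subtree starting at a node consists of consecutive nodes. At any stage of the reading, every vacant slot belongs to the last node read or to one of its ancestors.

### 3.2. The semigroup

Suppose $x_m=n\ge2$ and $1\le i\le n$. To *delete slot $i$ of $m$*, replace $x_m$ by $n-1$ and blank out the subtree in that slot, if there is one. Call the resulting word $x^{m,i}$. It lies in $K$, and its tree is the old tree with that slot removed. When $n=2$, position $m$ becomes blank, and the content of its other slot moves up to the place that $m$ occupied.

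Let $C_k\subset C(K)$ be the finite-dimensional space of functions of the first $k$ letters. For $f\in\bigcup_kC_k$ define
$$Lf(x)=\sum_{(m,i)\text{ a slot of }x}\bigl(f(x^{m,i})-f(x)\bigr).$$
A deletion at $m>k$ does not change the first $k$ letters. The effect on them of a deletion at $m\le k$ depends only on those letters. So $L$ maps $C_k$ into itself, and there it is the generator of a finite Markov chain.

The contractions $e^{tL}$ on the spaces $C_k$ are consistent. They extend to a strongly continuous Markov semigroup $(T_t)$ on $C(K)$, whose generator extends $L$.

**Lemma 3.** *For $t>0$, every $T_t^*\delta_x$ is concentrated on the countable set of eventually blank words.*

*Proof.* Give the slots of $x$ independent exponential clocks of rate one. Delete each slot when its clock rings, except that at each node the slot with the largest clock is never deleted. Let $x(t)$ be the word at time $t$.

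As long as a surviving node has at least two slots, each is deleted at rate one. So the first $k$ letters of $x(t)$ follow the chain generated by $L$ on $C_k$. Hence $T_t^*\delta_x$ is the law of $x(t)$.

If $x$ has finitely many nodes, there is nothing to prove. Otherwise König's lemma gives an infinite branch $m_1<m_2<\cdots$. The subtree starting at $m_{j+1}$ is infinite, so it contains every node from $m_{j+1}$ on.

The slot of $m_j$ containing $m_{j+1}$ is deleted by time $t$ if its clock rings before $t$ and before the clock of one specified other slot of $m_j$. These events are independent, and each has probability $(1-e^{-2t})/2$. Almost surely one of them occurs, and then $x(t)$ is eventually blank. ∎

By Corollary 2, $X=B(T,c_0)$ has separable dual and is isomorphic to a complemented subspace of $C[0,1]$.

### 3.3. A subspace on which the generator is bounded

Define $e_j\in C_j$ as follows. If $j$ is not a leaf of $x$, put $e_j(x)=0$. If $x_j=\pm$, put
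$$e_j(x)=\pm\prod_{m\text{ a proper ancestor of }j}x_m^{\varepsilon_m-1}.$$
The signs of leaves can be changed freely. Therefore, for finitely supported $(a_j)$,
$$\Big\|\sum_j a_je_j\Big\|_\infty=\sup_{x\in K}\sum_j|a_j|\,|e_j(x)|.\tag{3}$$
Thus $(e_j)$ is a normalized 1-unconditional basis of its closed span $Y\subset C(K)$.

**Lemma 4.** *$Y$ embeds isomorphically into $X$.*

*Proof.* Deletions create no leaves, so $Le_j(x)=0$ if $j$ is not a leaf of $x$.

Suppose $j$ is a leaf. Only deletions at its ancestors change $e_j$. At an ancestor $m$ with $x_m=n$, one deletion makes $e_j$ zero. Each of the other $n-1$ multiplies it by $(1-1/n)^{\varepsilon_m-1}$. This also holds for $n=2$, since $1^{\varepsilon_m-1}=1$. The contribution of $m$ to $Le_j(x)/e_j(x)$ is therefore
$$(n-1)(1-1/n)^{\varepsilon_m-1}-n=-n\bigl(1-(1-1/n)^{\varepsilon_m}\bigr).$$
Its modulus is at most $n\varepsilon_m\log\frac n{n-1}\le2\varepsilon_m$.

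Summing over $m$ gives $|Le_j|\le2|e_j|$ pointwise. By (3), $\|Ly\|_\infty\le2\|y\|_\infty$ on the linear span of the $e_j$. Proposition 1(b) now gives $\|y\|_\infty\le\|y\|_X\le7\|y\|_\infty$. ∎

**Lemma 5.** *$Y$ contains no copy of $c_0$.*

*Proof.* For a finite linear combination $y$ of the $e_j$, let $|y|_k$ be the supremum of $|y(x)|$ over words in $K$ whose first $k$ letters are blank. This is also the supremum of $y(x)$ over complete such words. Indeed, we may keep the letters up to the end of the support of $y$, fill the remaining vacant places with leaves, and adjust signs.

We first show that
$$\|y\|_\infty\le\frac{2}{1-2^{-1/2}}\,|y|_k\qquad\text{if }y\in\operatorname{span}\{e_j:j>k\}.\tag{4}$$
Let $x\in K$. We may assume that it has a node in $[1,k]$. Its nodes beyond $k$ form subtrees occupying slots that are vacant after $k$ letters. Each such subtree, with all other positions blanked, is a word in $K$ whose first $k$ letters are blank.

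The nodes owning these slots lie on one chain. Each factor $x_m^{\varepsilon_m-1}$ with $x_m\ge2$ is at most $2^{-1/2}$. So if a node $m$ of the chain has $d$ proper ancestors, the subtrees in its vacant slots contribute to $|y(x)|$ at most
$$2^{-d/2}\,x_m\,x_m^{\varepsilon_m-1}|y|_k\le2\cdot2^{-d/2}|y|_k .$$
Summing over $d\ge0$ proves (4). The constant in (4) is less than $7$.

Now let $(y_i)$ be a normalized block basis of $(e_j)$, and write $y_F=\sum_{i\in F}y_i$.

*Claim.* For all $h,k\ge0$ there are a finite set $F$ and a complete word $x$ such that the support of $y_F$ and the nodes of $x$ lie beyond $k$, and $y_F(x)\ge2^h/7$.

For $h=0$ this follows from (4). Assume it for $h$ and all $k$. Given $k$, put $m=k+1$. Choose successively $N_m$ pairs $(F_l,x^l)$ for $h$, with their supports and nodes in successive disjoint intervals beyond $m$. Let $x$ have the letter $N_m$ at position $m$, the non-blank letters of the $x^l$ at their own positions, and blanks elsewhere. Then $x$ is complete, and for $F=\bigcup_lF_l$,
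$$y_F(x)=N_m^{\varepsilon_m-1}\sum_{l=1}^{N_m}y_{F_l}(x^l)\ge2^{h+1}/7 .$$
This proves the claim.

So no normalized block basis is equivalent to the basis of $c_0$. The Bessaga–Pełczyński selection principle finishes the proof. ∎

Since $X^*$ is separable, $Y$ contains no $\ell_1$. By James's theorem, a space with an unconditional basis that contains neither $c_0$ nor $\ell_1$ is reflexive. Thus $Y$ is reflexive. The other assertions of Theorem A follow from (F1) and (F2). ∎

## 4. Proof of Theorem B

Let $\mathbb T$ be the tree of finite strictly increasing sequences of positive integers. The *depth* $|s|$ of a node is its length. Its *label* is its last entry, and the root has label $0$. Order $\mathbb T$ lexicographically, with each node preceding its extensions.

For $a>0$ put
$$n_a(d)=4^{\lceil d^a\rceil},\qquad m_a(d)=n_a(1)\cdots n_a(d),\qquad m_a(0)=1.$$
Then $\log m_a(d)\asymp d^{a+1}$. Let $K_a$ consist of the subtrees $A\subset\mathbb T$, containing the root and closed under initial segments, such that:

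- each node of depth $d-1$ has at most $n_a(d)$ children in $A$;
- labels strictly increase along the lexicographic order of $A$.

This is a closed subset of $\{0,1\}^{\mathbb T}$, and it is stable under passing to subtrees.

Keep each non-root node of $\mathbb T$ independently with probability $e^{-t}$, and let $\mathcal C_t$ be the component of the root. Put
$$T_tf(A)=\mathbb E f(A\cap\mathcal C_t).$$
This is a Markov semigroup on $C(K_a)$. It is strongly continuous, as one checks on functions of finitely many coordinates. On $K_a^M$ use $M$ independent copies of $\mathcal C_t$. This gives a semigroup, still denoted by $(T_t)$, on
$$E_a=\Big(\bigoplus_{M\ge1}C(K_a^M)\Big)_{c_0}=C_0\Big(\bigsqcup_M K_a^M\Big).$$
Let $X_a=B(T,c_0)\subset E_a$.

An infinite $A\in K_a$ has an infinite branch. If $s$ is on that branch, every node of $A$ not extending $s$ precedes $s$, since otherwise its label would exceed infinitely many labels. There are only finitely many such nodes. For $t>0$ the branch is almost surely cut, so $A\cap\mathcal C_t$ is almost surely finite. Thus Corollary 2 applies to $X_a$.

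For $g\in E_a$, let $q_N(g)$ be the supremum of $|g|$ on $K_a\sqcup\dots\sqcup K_a^N$.

**Lemma 6.** *Let $a<b$, let $U:C(K_b)\to X_a$ be a contraction, and let $N\ge1$ and $\eta>0$. There are $f\in C(K_b)$ and $A\in K_b$ such that*
$$0\le f\le1,\qquad q_N(Uf)\le\eta,\qquad T_tf(A)\ge\tfrac12\quad(0\le t\le\log2).$$

*Proof.* By Proposition 1(c), fix $\tau>0$ with $\|\iota-T_\tau\iota\|_{X_a\to E_a}\le\eta/2$. Let $H$ be a large integer, and put $\nu=m_b(H)$ and $\delta=2^H/\nu$.

*Construction.* The tree $A$ will have height $H$, with exactly $n_b(d)$ children at each node of depth $d-1<H$. We choose its leaves $s_1,\dots,s_\nu$ in lexicographic order. The shape of the tree prescribes the initial segment that $s_i$ shares with $s_{i-1}$, which is empty for $i=1$. We complete it by $v+1,v+2,\dots$, where $v$ exceeds all earlier labels and is otherwise free.

For $A'\in K_b$ put
$$f_i(A')=\min\bigl(1,\ \delta\,\#\{j\le i:s_j\in A'\}\bigr),\qquad h_i=(f_i-f_{i-1})/\delta,\qquad g_i=Uh_i,$$
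and let $f=f_\nu$. We have $0\le h_i(A')\le1_{\{s_i\in A'\}}$, and each $A'$ has finitely many nodes of depth $H$. So, with the earlier leaves fixed, $h_i\to0$ pointwise as $v\to\infty$. Hence $h_i$ and $g_i$ tend weakly to $0$.

For $g\in E_a$, let $g^{[l]}$ be $g$ evaluated after removing all nodes with label greater than $l$ from its arguments. On the first $N$ components, $g\mapsto g^{[l]}$ has finite rank. Also $q_N(g-g^{[l]})\to0$ as $l\to\infty$.

Start with $l_0=0$. At step $i$, choose first $s_i$ and then $l_i>l_{i-1}$ so that
$$q_N(g_i-g_i')\le1/\nu,\qquad\text{where } g_i'=g_i^{[l_i]}-g_i^{[l_{i-1}]}.$$
Then $|g_i'|\le2$. Moreover, $g_i'$ vanishes unless one of its arguments has a label in $I_i=(l_{i-1},l_i]$.

*Upper estimate.* Fix $A'\in K_a$ and $d\ge1$. At most $2m_a(d)$ of the intervals $I_i$ contain the label of a node of $A'$ of depth at most $d$.

For any other interval, all nodes of $A'$ with labels in it have the same ancestor of depth $d$. Indeed, suppose two such nodes $u<u'$ had different ones. Then the ancestor of $u'$ would lie between $u$ and $u'$, so its label would be in the interval. The common ancestor lies in $\mathcal C_\tau$ with probability $e^{-\tau d}$. Hence
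$$\sum_i\mathbb P(A'\cap\mathcal C_\tau\text{ has a label in }I_i)\le2m_a(d)+\nu e^{-\tau d}.$$
Since $Uf=\delta\sum_i g_i$, we obtain
$$q_N(T_\tau Uf)\le\frac{2^H\bigl(1+4Nm_a(d)\bigr)}{m_b(H)}+2N2^He^{-\tau d}.$$
Take $d=\lceil H/\tau\rceil$. Both terms tend to $0$ as $H\to\infty$, because $a<b$. So $q_N(Uf)\le\eta$ for large $H$.

*Lower estimate.* Since $f$ increases under inclusion, it suffices to treat $t=\log2$. Let $W=\delta\,\#\{i:s_i\in\mathcal C_t\}$, so that $\mathbb EW=1$. Grouping pairs of leaves by the depth of their last common ancestor gives
$$\mathbb EW^2\le\sum_{j=0}^H\frac{2^j}{m_b(j)}\le2 .$$
Therefore $T_tf(A)=\mathbb E\min(1,W)\ge\mathbb E(W-W^2/4)\ge\frac12$. ∎

**Proposition 7.** *If $a<b$, then $X_b$ does not embed into $X_a$.*

*Proof.* Suppose it does. Compose an embedding with $R_0:E_b\to X_b$, which is bounded by Proposition 1(b), and rescale. This gives a contraction $U:E_b\to X_a$ and $c>0$ such that $\|UF\|\ge c\|R_0F\|_\infty$ for all $F$.

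Fix $n$. For $j\le n$ define $U_j:C(K_b)\to X_a$ by $U_jf=U(f\circ\mathrm{pr}_j)$. Here $f\circ\mathrm{pr}_j$ is defined on $K_b^n$ and extended by zero to the other components.

The space $X_a$ sits isometrically in a $c_0$-sum, with coordinates $(D_kx)|_{K_a^M}$ indexed by $(k,M)$. The coordinates with $k,M\le N$ have norm at most $\frac32 2^Nq_N(x)$.

Apply Lemma 6 successively to $U_1,\dots,U_n$, obtaining $f_j$ and $A_j$. At step $j$, choose $N$ so that the earlier vectors $U_if_i$ have norm at most $1/n$ in all coordinates with $\max(k,M)>N$. Then choose $\eta$ so that $U_jf_j$ has norm at most $1/n$ in the remaining coordinates. In each coordinate, at most one of the $n$ vectors has norm greater than $1/n$.

Thus $F=\sum_jf_j\circ\mathrm{pr}_j$ satisfies $\|UF\|\le2$. On the other hand,
$$R_0F(A_1,\dots,A_n)\ge\frac n2\int_0^{\log2}e^{-t}\,dt=\frac n4 .$$
This is a contradiction for $n>8/c$. ∎

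So the spaces $X_a$ are pairwise non-isomorphic. Let $S$ be the set of $a$ for which $X_a$ is isomorphic to a Banach lattice. For $a\in S$, (F1) and (F2) give an ordinal $\alpha_a$ with $X_a\cong C[0,\alpha_a]$. By Proposition 7, $a\mapsto\alpha_a$ is strictly increasing. Hence $S$ is a well-ordered subset of $\mathbb R$, so it is countable. The spaces $X_a$ with $a\notin S$ prove Theorem B. ∎

## 5. Proof of Theorem C

Let $E$ be the Banach space of measurable functions $f:(0,1)\to\mathbb R^{\mathbb N}$ with
$$\|f\|=\Big(\int_0^1\|f(s)\|_{\ell_{4+s}}^3\,ds\Big)^{1/3}<\infty .$$
Extend functions by zero to $s\le0$, and put $T_tf(s)=f(s-t)$. These operators are contractions because $\ell_p$-norms decrease as $p$ increases. Functions with finitely many nonzero coordinates, each in $L_3$, are dense by dominated convergence. So the semigroup is strongly continuous. Let $X=B(T,\ell_3)$.

**Lemma 8.** *$X$ is isomorphic to a complemented subspace of $Z=(\bigoplus_n\ell_{p_n})_{\ell_3}$ for some $p_n\in[4,5]$. Every infinite-dimensional closed subspace of $X$ contains $\ell_3$.*

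*Proof.* For $h=1/M$, let $I_l=((l-1)h,lh)$ and $F_h=(\bigoplus_{l=1}^{M-1}\ell_{4+lh})_{\ell_3}$. Define
$$A_h:E\to F_h,\quad A_hf=\Big(h^{-2/3}\int_{I_l}f\Big)_l,\qquad\quad V_h:F_h\to E,\quad V_hz=h^{-1/3}\sum_l1_{I_{l+1}}z_l .$$
Both are contractions, since $s<lh$ on $I_l$ and $s>lh$ on $I_{l+1}$.

The operator $S_h=V_hA_h$ replaces $f$ on each interval by its average over the preceding interval. Minkowski's inequality gives
$$\|f-S_hf\|\le\frac1h\int_0^{2h}\|f-T_tf\|\,dt .$$
Using $\|LR_k\|\le2\cdot4^k$ and Proposition 1(c), we get
$$\|(I-S_h)R_k\|\le4^{k+1}h,\qquad \lim_{h\to0}\|(I-S_h)\iota\|=0.\tag{5}$$

Put $h_k=4^{-k-10}$. For $x\in X$ write $D_kx=R_{k+5}D_kx+D_k(I-R_{k+5})x$. By (2) and (5),
$$\|(I-S_{h_k})D_kx\|\le\tfrac1{256}\|D_kx\|+\tfrac1{16}\|D_{k+6}x\| .$$
Let $S=\bigoplus_kS_{h_k}$, acting on $\ell_3(E)$. Then
$$\|I_X-QSJ\|\le9\cdot\tfrac{17}{256}<1,$$
so $QSJ$ is invertible. Since $S$ factors through $Z=(\bigoplus_kF_{h_k})_{\ell_3}$, so does $I_X$. This proves the first assertion.

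The operator $A_hV_h$ is a finite sum of formal inclusions $\ell_{4+lh}\to\ell_{4+(l+1)h}$, so it is strictly singular. Hence so is $S_h^2$. By (5), $S_h^2\iota\to\iota$ in norm, so $\iota$ is strictly singular. Proposition 1(d) gives the second assertion. ∎

In particular, $X$ contains no $\ell_p$ with $p\ne3$.

**Lemma 9.** *$X$ does not embed into an $\ell_3$-sum of finite-dimensional spaces.*

*Proof.* Let $u_j(s)=s\,\mathbf e_j$, where $\mathbf e_j$ is the $j$-th unit vector. Then $u_j\in\operatorname{dom}L$, and $Lu_j$ is the constant function $-\mathbf e_j$. By Proposition 1(b),
$$\|u_j\|_X\ge4^{-1/3},\qquad\Big\|\sum_j a_ju_j\Big\|_X\le4\|a\|_{\ell_4}.$$
So $(u_j)$ is seminormalized and weakly null, and no subsequence is equivalent to the basis of $\ell_3$. In an $\ell_3$-sum of finite-dimensional spaces, every seminormalized weakly null sequence has such a subsequence. ∎

**Lemma 10.** *$X$ has no unconditional basis.*

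*Proof.* Regard $X$ as the range of a projection $P$ on $Z$. Let $\pi_n$ be the coordinate projection onto $\ell_{p_n}$. Suppose $(x_i)$ is a normalized unconditional basis of $X$, and let $x_i^*\in Z^*$ be its coefficient functionals composed with $P$. Both sequences are weakly null, since $Z$ is reflexive.

*Step 1: for each $n$, $x_i^*(\pi_nx_i)\to0$.*

Otherwise these numbers stay away from $0$ along a subsequence. Write $p=p_n$, and let $p'$ be the conjugate exponent. Along that subsequence, $(\pi_nx_i)$ and $(\pi_n^*x_i^*)$ are seminormalized and weakly null in $\ell_p$ and $\ell_{p'}$. Pass to a further subsequence on which both are equivalent to the unit vector bases. For scalars finitely supported on it,
$$\Big\|\sum a_ix_i\Big\|\gtrsim\|a\|_p,\qquad\Big\|\sum b_ix_i^*\Big\|\gtrsim\|b\|_{p'} .$$
Given $a$, take a norm-one functional $x^*$ norming $\sum a_ix_i$, and put $b_i=x^*(x_i)$ on the support of $a$. Unconditionality gives $\|\sum b_ix_i^*\|\lesssim1$. Hence
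$$\Big\|\sum a_ix_i\Big\|=\sum a_ib_i\lesssim\|a\|_p.$$
So $X$ contains $\ell_p$, contrary to Lemma 8.

*Step 2: an embedding forbidden by Lemma 9.*

By Step 1 there are integers $n_i\ge0$ with $n_i\to\infty$ such that
$$y_i=\sum_{n>n_i}\pi_nx_i\quad\text{satisfies}\quad x_i^*(y_i)\ge\tfrac12\quad\text{for all }i.$$
Let $(\epsilon_i)$ be independent random signs. For a finite sum $x=\sum a_ix_i$, put
$$Vx=\sum_i\epsilon_ia_iy_i\in L_3(Z)=\Big(\bigoplus_nL_3(\ell_{p_n})\Big)_{\ell_3}.$$
Omitting terms from a random sign sum does not increase its $L_3$-norm. Thus
$$\|Vx\|^3=\sum_n\mathbb E\Big\|\sum_{i:\,n_i<n}\epsilon_ia_i\pi_nx_i\Big\|^3\le\mathbb E\Big\|\sum_i\epsilon_ia_ix_i\Big\|^3\lesssim\|x\|^3 .$$
The sign changes $M_\epsilon x_i=\epsilon_ix_i$ are uniformly bounded on $X$, and
$$\mathbb E\,[M_\epsilon P(Vx)(\epsilon)]=\sum_i a_i\,x_i^*(y_i)\,x_i .$$
By unconditionality the right side has norm $\gtrsim\|x\|$. Hence $V$ extends to an isomorphic embedding of $X$.

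For each $n$, only finitely many $i$ satisfy $n_i<n$. So the $n$-th coordinate of $V$ has finite rank. This contradicts Lemma 9. ∎

Finally, suppose $X$ is isomorphic to a Banach lattice. That lattice is separable and reflexive, hence order continuous, and it has finite cotype. If it is purely atomic, its atoms form an unconditional basis, contrary to Lemma 10.

Otherwise it has a nonzero atomless band. This band is a Köthe function space over an atomless probability space and contains the bounded functions [LT, II, 1.b.14]. In a lattice of finite cotype, the Maurey–Khintchine inequality [LT, II, 1.d.6 and §1.f] states that
$$\mathbb E\Big\|\sum\epsilon_iz_i\Big\|\asymp\Big\|\Big(\sum|z_i|^2\Big)^{1/2}\Big\|.$$
Such a lattice is also $q$-concave for some $q<\infty$. The inclusion of $L_\infty$ into the band is therefore $q$-summing [LT, II, 1.d.10].

Pietsch domination and order continuity give a probability $\mu$, absolutely continuous with respect to the given one, with $\|f\|\lesssim\|f\|_{L_q(\mu)}$ for bounded $f$. (Order continuity allows the purely finitely additive part of the dominating measure to be discarded.) Restrict to a set of positive measure on which the density of $\mu$ is bounded. There the lattice norm lies between multiples of the $L_1$-norm and the $L_q$-norm. By Khintchine's inequality, a Rademacher sequence on that set spans $\ell_2$. This contradicts Lemma 8 and completes the proof of Theorem C. ∎

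## 6. Proof of Theorem D

Let $G=\{-1,1\}^{\mathbb N}$, with Haar measure and coordinate functions $r_i$. Given rates $\lambda_i>0$, let $\mu_t$ be the product probability under which $r_i$ has mean $e^{-t\lambda_i}$. Put $T_tf=\mu_t*f$. On the Walsh functions $w_A=\prod_{i\in A}r_i$ we have
$$T_tw_A=\exp\Big(-t\sum_{i\in A}\lambda_i\Big)w_A .$$
So $(T_t)$ is a strongly continuous contraction semigroup on $L_1(G)$. By Proposition 1(a), $X=B(T,\ell_1)$ is isomorphic to a complemented subspace of $\ell_1(L_1(G))\cong L_1$.

### 6.1. Constant rates

Take $\lambda_i=1$. Then $L=-I$ on the span of the $r_i$. By Proposition 1(b) and Khintchine's inequality, $X$ contains $\ell_2$.

Since $L_1$ contains $\ell_q$ for $1<q<2$, it suffices to show that $X$ does not. Suppose $W\subset X$ is isomorphic to such an $\ell_q$. By Proposition 1(c) and (d), the norms of $X$ and $L_1$ are equivalent on $W$, and there is $\tau>0$ with
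$$\|T_\tau w\|_1\ge\tfrac12\|w\|_1\qquad(w\in W).$$

Choose $1<s<q<u\le2$ with $u-1\le e^{2\tau}(s-1)$. Bonami's inequality [Bn] says that $T_\tau:L_s\to L_u$ is then a contraction. Since $W$ has type $q>s$, the Maurey–Rosenthal theorem ([R2], [AK, Chapter 7]) gives a probability density $\varphi>0$ and a constant $C$ with
$$\Big(\int|w|^s\varphi^{1-s}\Big)^{1/s}\le C\|w\|_1\qquad(w\in W).$$

Let $A=\{\varphi\le M\}$. For large $M$, Hölder's inequality gives $\|1_{G\setminus A}w\|_1\le\frac14\|w\|_1$ on $W$. Also $\|1_Aw\|_s\le CM^{1-1/s}\|w\|_1$. Hence
$$\tfrac14\|w\|_1\le\|T_\tau(1_Aw)\|_1\le\|T_\tau(1_Aw)\|_u\le CM^{1-1/s}\|w\|_1 .$$
So $\ell_q$ embeds into $L_u$. This is impossible, because $L_u$ has type $u>q$.

### 6.2. Slowly increasing rates

Take $\lambda_i=\log\log(i+2)$. For $t>0$, the eigenvalues of $T_t$ tend to $0$, so $T_t$ is compact on $L_2$. By truncation, it maps uniformly integrable subsets of $L_1$ to relatively compact sets. So it maps weakly null sequences to norm null sequences. By Proposition 1(c), so does $\iota$.

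By Proposition 1(d), a normalized weakly null sequence in $X$ would therefore have a subsequence equivalent to the basis of $\ell_1$, which is impossible. Thus $X$ has the Schur property.

The operator $R_0$ is convolution with $\nu=\int_0^\infty e^{-t}\mu_t\,dt$. We claim that $\nu$ is singular. Let $\sigma_n$ be the average of the $r_i$ over $2^n<i\le2^{n+1}$. Under any product probability, Chebyshev's inequality and the Borel–Cantelli lemma show that, almost surely, $\sigma_n$ is eventually within $2^{-n/4}$ of its mean.

That mean is $0$ for Haar measure, and at least $(\log(2^{n+1}+2))^{-t}$ for $\mu_t$. So the set
$$\{\sigma_n>2^{-n/4}\text{ for all large }n\}$$
has Haar measure $0$ and $\mu_t$-measure $1$ for every $t$. This proves the claim.

For $\omega\in G$, let $\phi_{n,\omega}$ be the $L_1$-normalized indicator of the set of points sharing their first $n$ coordinates with $\omega$. Since $R_0:L_1\to X$ is bounded, $\omega\mapsto R_0\phi_{n,\omega}$ is a uniformly bounded $X$-valued martingale.

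If $X$ had the Radon–Nikodým property, this martingale would converge for almost every $\omega$ in $X$, and hence in $L_1$. But as measures, $R_0\phi_{n,\omega}$ converges weak* to the singular probability $\nu*\delta_\omega$. So $X$ fails the Radon–Nikodým property.

Neither of the two spaces is isomorphic to $\ell_1$ or $L_1$. These are the only separable infinite-dimensional $L_1$-spaces up to isomorphism, so (F2) completes the proof of Theorem D. ∎

**Remaining questions.** These arguments do not decide Problem 1 for complemented subspaces of $C(K)$ with $K$ countable. Nor do they decide Problem 2 for complemented subspaces of $L_p$ with $1<p<\infty$, $p\ne2$.
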